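\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\|#1\right\|}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Cal}{Cal}
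\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\title[Optimal destabilizers of non-uniruled surfaces]{Optimal destabilizers and a numerical criterion\protect\\for constant scalar curvature\protect\\on non-uniruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a polarized surface which is not uniruled, we reduce the existence of a constant scalar curvature K\"ahler metric to finitely many polynomial conditions, determined by intersection numbers of curves of bounded degree. We also describe the optimal destabilizer in Donaldson's lower bound of the Calabi functional. It is a piecewise rational family of divisors on the log resolution of one such curve. It follows that the infimum of the Calabi functional is constructible in families of these surfaces, and that K-semistability is Zariski open. A minimal surface has constant scalar curvature metrics in all ample classes exactly when all its contractible curves contract to log canonical singularities.
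\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Donaldson's lower bound of the Calabi functional \cite{Don05} was modelled on the Yang--Mills theory of Atiyah and Bott \cite{AB83}. Hisamoto \cite{His26} has shown that the bound is sharp, and Trusiani \cite{Tru26} has shown that uniform K-stability characterizes the existence of constant scalar curvature K\"ahler (cscK) metrics. Both theorems answer an analytic question by an optimization over all test configurations. For a vector bundle on a curve much more is known. The optimum is the Harder--Narasimhan filtration, which is a finite object. Stability can be tested on a bounded family, and the Harder--Narasimhan type stratifies any family of bundles. We prove the corresponding statements for all polarized surfaces of nonnegative Kodaira dimension.

We first fix the notation. Throughout, $X$ is a smooth complex projective surface which is not uniruled, so that $K_X$ is pseudoeffective, and $L$ is an ample line bundle. Put
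\begin{equation*}
 V:=L^2,\qquad \bar S:=-2K_X\cdot L/V\leq0,\qquad
 \Cal(\omega)^2:=\frac1V\int_X(S(\omega)-\bar S)^2\omega^2
\end{equation*}
for K\"ahler forms $\omega\in c_1(L)$. Choose an integer $m\geq1$ such that $mL$ is very ample and $mL-K_X$ is nef, and set
\begin{equation*}
 d_0:=25m^3V^2,\qquad c_0:=(9m^4V)^{-1}.
\end{equation*}

A {\em profile} consists of a birational morphism $\pi\colon Y\to X$ from a smooth projective surface, a number $x_+\in\R$, and effective $\R$-divisors
\begin{equation*}
 Z(x)=\sum_{i=1}^rz_i(x)E_i\qquad(x\leq x_+)
\end{equation*}
on $Y$. We require that each $z_i$ is continuous, convex, and zero for $x\ll0$, and that $P(x):=L-Z(x)$ is nef. Pull-backs by $\pi$ are omitted from the notation. With
\begin{equation*}
 \kappa(Z):=(K_Y+Z_{\red})\cdot(L-Z),
\end{equation*}
where $Z_{\red}$ is the reduced support, we define
\begin{equation}\label{eq:M}
 M(Z):=\frac1V\int_{-\infty}^{x_+}\left[2\kappa(Z(x))+\bar SP(x)^2\right]dx.
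\end{equation}
The integrand vanishes where $Z(x)=0$. Let $\mu_Z$ be the probability measure on $(-\infty,x_+]$ with $\mu_Z([x,x_+])=P(x)^2/V$, and put
\begin{equation*}
 F(Z):=M(Z)+\frac12\int_\R(x-\bar S)^2d\mu_Z(x).
\end{equation*}

For a reduced, possibly empty, curve $D\subset X$, let $Y_D\to X$ be its minimal log resolution. We call a profile {\em standard} if $Y=Y_D$ for some $D$ with $L\cdot D\leq d_0$, the $E_i$ are the components of the total transform of $D$, and $P(x_+)^2\geq c_0$. In the next two theorems, $N$ is an integer depending only on $m$ and $V$.

\begin{thm}\label{thm:criterion}
The class $c_1(L)$ contains a cscK metric if and only if $M(Z)>0$ for every nonzero standard profile which is piecewise affine with at most $N$ pieces. The surface $(X,L)$ is K-semistable if and only if $M(Z)\geq0$ for the same profiles.
\end{thm}

This is a finite criterion. By Lemma~\ref{lem:types}, the curves $D$ fall into finitely many numerical types. For each type, the profiles in question are parametrized, through their break points and the values there, by finitely many semialgebraic sets, and on each of these $M$ is a cubic polynomial with rational coefficients. Once the types are listed, the existence of a cscK metric is therefore decided by real quantifier elimination.

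\begin{thm}\label{thm:HN}
We have
\begin{equation}\label{eq:main}
 \inf_{\omega\in c_1(L)}\Cal(\omega)^2=-2\min_ZF(Z).
\end{equation}
The minimum is attained by a standard profile with $x_+\leq0$ and with at most $N$ pieces, on each of which
\begin{equation*}
 Z(x)=A+Bx+C/x
\end{equation*}
for fixed $\R$-divisors $A,B,C$. The measure $\mu_{(X,L)}:=\mu_Z$ does not depend on the minimizer, and it is the limit distribution of $S(\omega_j)$ for every minimizing sequence $\omega_j$ of the Calabi functional. If $(X,L)$ is K-unstable, the optimal destabilizing geodesic ray is the maximal ray of the non-Archimedean potential $\varphi_Z-\bar S$, where
\begin{equation}\label{eq:potential}
 \varphi_Z(v):=\max_{x\leq x_+}\bigl(x-v(Z(x))\bigr).
\end{equation}
\end{thm}

\begin{thm}\label{thm:families}
In a smooth family of non-uniruled polarized surfaces over a scheme of finite type over $\C$, the measure $\mu_{(X_s,L_s)}$ takes finitely many values, each on a constructible set. The infimum of the Calabi functional is Zariski upper semicontinuous, and the K-semistable locus is Zariski open.
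\end{thm}

We call a reduced curve {\em contractible} if its intersection matrix is negative definite. By Grauert's theorem it then contracts to normal analytic singularities.

\begin{thm}\label{thm:dream}
Suppose that $K_X$ is nef. Every ample class on $X$ contains a cscK metric if and only if every contractible curve on $X$ contracts to log canonical singularities.
\end{thm}

We now recall earlier work. The optimal destabilizing ray was constructed by Xia \cite{Xia21}, and the problem of describing the maximizer is left aside in \cite{His26}. Sz\'ekelyhidi studied it for toric manifolds \cite{Sze08}; see also \cite{LSY26}. He determined it on a ruled surface \cite{Sze09}, and that example is the model for the shape of the profile in Theorem~\ref{thm:HN}. A computable criterion for K-stability is asked for by Tian and Zhang \cite{TZ26}.

Openness of K-semistability is a theorem of Blum--Liu--Xu \cite{BLX22} and Xu \cite{Xu20} in the Fano case. For general polarizations, Dervan \cite{Der25} proved that the cscK condition is very general when the automorphism group is discrete. Zhang and Zhou \cite{ZZ26} proved its Zariski openness for surfaces under a non-collapsing hypothesis. The survey \cite{BJ26} describes the general openness questions as wide open.

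For $Z(x)=(x+c)_+D$ and $x_+=0$, the inequality $M(Z)\geq0$ is the slope inequality of Ross and Thomas \cite{RT06}, which Odaka extended to flag ideals \cite{Oda13a}. The slicing of a test configuration in Section~\ref{sec:slice} is the Legendre transform of Ross and Witt Nystr\"om \cite{RWN14}. Integral formulas of the type \eqref{eq:M}, including the term $Z_{\red}$, appear in Xia's work on test curves \cite{Xia23}.

The ``only if'' half of Theorem~\ref{thm:dream} follows the ideas of Panov--Ross \cite{PR09} and Odaka \cite{Oda13b}. The ``if'' half was known when $X$ has no negative curves, by Chen \cite{Chen00} and Chen--Cheng \cite{CC21}, who speak of Calabi dream manifolds. Its proof uses the Zariski decomposition familiar from the $J$-equation on surfaces \cite{DMS}.

The proofs of the first three theorems have three steps. First, a destabilizer may be cut off at the last level where its integrand is negative. At that level the Hodge index theorem bounds the degree of the whole support (Lemma~\ref{lem:degree}). Second, the coefficient of $P^2$ is nonpositive, so we lose nothing by pushing the profile down to $Y_D$. What remains is a variational problem for finitely many convex functions of one variable. Third, distinct curves meet nonnegatively, and this sign forces a minimizer to have a bounded number of pieces (Proposition~\ref{prop:regularity}). The first two steps use that $X$ is not uniruled. We make no claim for rational or ruled surfaces, or in higher dimension.

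\section{Preliminaries on test configurations and nef divisors}
\subsection{Non-Archimedean functionals}
We use the conventions of \cite{BHJ17}. A normal ample test configuration is identified with its potential $\varphi$, a function on valuations. We write $\mu_\varphi$ for its Duistermaat--Heckman measure and $\cL$ for its compactified polarization, pulled back to a model dominating the product. Then
\begin{equation}\label{eq:NA}
 \begin{split}
 VM^{\NA}(\varphi)&=V\int A_X\MA(\varphi)+K_X\cdot\cL^2+\frac{\bar S}3\cL^3,\\
 V(I-J)^{\NA}(\varphi)&=L\cdot\cL^2-\frac23\cL^3,\qquad
 \frac13\cL^3=V\int x\,d\mu_\varphi,
 \end{split}
\end{equation}
where $A_X$ is the log discrepancy. K-semistability means $M^{\NA}\geq0$ on all test configurations. Put
\begin{equation*}
 F(\varphi):=M^{\NA}(\varphi)+\frac12\int(x-\bar S)^2d\mu_\varphi.
\end{equation*}
Since $X$ is not uniruled, no nontrivial connected linear algebraic group acts on it faithfully. Trusiani's theorem then takes the following form. The equivalence of the usual formulations of uniform K-stability is shown in \cite[Sections 7 and 8]{BHJ17}.

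\begin{prop}[Trusiani {\cite[Theorem A]{Tru26}}]\label{prop:YTD}
The class $c_1(L)$ contains a cscK metric if and only if there is $\delta>0$ such that $M^{\NA}\geq\delta(I-J)^{\NA}$ on all test configurations.
\end{prop}

Let $\nu_\omega$ be the push-forward of $\omega^2/V$ by $S(\omega)$, and let $W_2$ be the quadratic Wasserstein distance.

\begin{prop}[Consequence of Hisamoto \cite{His26}]\label{prop:donaldson}
We have $\inf\Cal^2=-2\inf_\varphi F(\varphi)$, and this number vanishes exactly when $(X,L)$ is K-semistable. For every $\omega$ and $\varphi$,
\begin{equation}\label{eq:wasserstein}
 W_2(\nu_\omega,\mu_\varphi)^2\leq\Cal(\omega)^2+2F(\varphi).
\end{equation}
\end{prop}
\begin{proof}
In the K-unstable case, \cite[Theorem 1.1]{His26} states that $\inf\Cal$ is the supremum of $-M^{\NA}(\varphi)/\norm{\varphi}_2$, where $\norm{\varphi}_2^2$ is the variance of $\mu_\varphi$. In the K-semistable case $\inf\Cal=0$, by \cite[Theorem 8.1, Propositions 2.7 and 9.7]{His26}. Optimizing over rational translations and scalings of $\varphi$ gives the first assertion.

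Let $\ell$ be the ray of $\varphi$ starting at $\omega$. Its initial velocity has distribution $\mu_\varphi$, and convexity of the K-energy gives
\begin{equation*}
 M^{\NA}(\varphi)\geq-\frac1V\int_X\dot\ell_0(S(\omega)-\bar S)\omega^2;
\end{equation*}
see \cite[Propositions 2.3 and 2.5]{His26}. Expanding $V^{-1}\int_X(S(\omega)-\dot\ell_0)^2\omega^2$ proves \eqref{eq:wasserstein}.
\end{proof}

\subsection{Nef divisors below $L$}
Let $Z\geq0$ be an $\R$-divisor on $Y$ with $P=L-Z$ nef. The number $\kappa(Z)$ does not change when $Z$ is pulled back to a higher model. Write
\begin{equation*}
 \kappa(Z)=K_X\cdot P+e(Z),\qquad e(Z):=(K_{Y/X}+Z_{\red})\cdot P\geq0.
\end{equation*}
Our assumptions on $K_X$ give
\begin{equation}\label{eq:K}
 K_X\cdot P\geq0,\qquad K_X\cdot P\geq K_X\cdot L-mL\cdot Z,\qquad -\bar S\leq2m.
\end{equation}
The Hodge index inequality $VP^2\leq(L\cdot P)^2$ gives the second relation in
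\begin{equation}\label{eq:PZ}
 V-P^2=L\cdot Z+P\cdot Z,\qquad P\cdot Z\geq(L\cdot P)(L\cdot Z)/V.
\end{equation}
If $P^2>0$ and $Z\ne0$, then $P\cdot Z>0$. This follows from \eqref{eq:PZ} unless $Z$ is exceptional, in which case $P\cdot Z=-Z^2$.

An effective $\R$-divisor $B\equiv L$ on $X$ has multiplicity at most $mV$ at every point. Hence $\ord_GB\leq mVA_X(G)$ for every prime divisor $G$ over $X$, by \cite[Proposition 9.5.13]{Laz04}. Since $L-(1-\e)Z$ is big, $(1-\e)Z$ is dominated by the pull-back of such a $B$. Therefore
\begin{equation}\label{eq:alpha}
 \ord_GZ\leq mVA_X(G),\qquad P\cdot Z\leq mVe(Z).
\end{equation}

We shall use Zariski decompositions in the following elementary form. Vectors are compared coordinatewise.

\begin{lem}\label{lem:least}
Let $E_1,\dots,E_r$ be $\R$-divisors with $E_i\cdot E_j\geq0$ for $i\ne j$, and let $\Lambda$ be a class. The closed convex set
\begin{equation*}
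 \cN:=\Bigl\{z\in\R^r:\bigl(\Lambda-\textstyle\sum_iz_iE_i\bigr)\cdot E_j\geq0\text{ for all }j\Bigr\}
\end{equation*}
is stable under coordinatewise minimum. If some element of $\cN$ dominates $y\in\R^r$, there is a least such element $\Pi(y)$. Its $j$-th inequality is an equality whenever $\Pi(y)_j>y_j$.
\end{lem}
\begin{proof}
Lowering $z_i$ preserves the $j$-th inequality for $j\ne i$. This gives stability under minimum, and hence the least element. If $\Pi(y)_j>y_j$ and the $j$-th inequality were strict, we could lower the $j$-th coordinate.
\end{proof}

\section{Test configurations and profiles}\label{sec:slice}
For a test configuration put $\vol_\varphi(x):=V\mu_\varphi([x,\infty))$.

\begin{prop}\label{prop:slice}
For every test configuration $\varphi$ there is a profile $Z$, with $x_+=\sup\varphi$, such that $\vol_\varphi(x)\leq P(x)^2$ for almost every $x\leq x_+$ and
\begin{align}
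 VM^{\NA}(\varphi)&\geq\int_{-\infty}^{x_+}\left[2\kappa(Z(x))+\bar S\vol_\varphi(x)\right]dx,\label{eq:sliceM}\\
 V(I-J)^{\NA}(\varphi)&=2\int_{-\infty}^{x_+}\left[L\cdot P(x)-\vol_\varphi(x)\right]dx.\label{eq:sliceJ}
\end{align}
Conversely, let $Z$ be a piecewise affine profile whose break points $x_j$, including $x_+$, are rational, and for which the $P(x_j)$ are semiample $\Q$-divisors. Then $\varphi_Z$ is a test configuration, and both inequalities are equalities for $\varphi=\varphi_Z$.
\end{prop}
\begin{proof}
Everything is compatible with translation, so assume $\sup\varphi=0$. Write
\begin{equation*}
 \varphi(v)=\max_j\bigl(x_j-v(\fa_j)/k\bigr),
\end{equation*}
where $kx_j$ is an integer, $kL\otimes\fa_j$ is globally generated, and one of the ideals $\fa_j$ is $\cO_X$. Choose $Y$ such that $\fa_j\cO_Y=\cO_Y(-kZ_j)$, and such that the $Z_j$ and the exceptional curves lie in a simple normal crossing divisor $E=\sum E_i$. For numbers $a_j\geq0$ and $x\leq0$, their lower convex hull is
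\begin{equation*}
 \min\Bigl\{\sum t_ja_j:t_j\geq0,\ \sum t_j=1,\ \sum t_jx_j\geq x\Bigr\}.
\end{equation*}
Let $z_i(x)$ be the hull of the numbers $\ord_{E_i}Z_j$. The divisor $Z(x)$ is a coefficientwise minimum of divisors $\sum t_jZ_j$, and each $L-\sum t_jZ_j$ is nef. By Lemma~\ref{lem:least}, $Z$ is a profile.

For almost every $x$, the number $\vol_\varphi(x)$ is the volume of the graded series of sections $s\in H^0(X,lL)$ such that $v(s)/l+\varphi(v)\geq x$ for all divisorial $v$; see \cite[Section 5]{BHJ17}. Taking $v=c\ord_{E_i}$ for all $c>0$, we find $\ord_{E_i}s\geq lz_i(x)$. Thus $\vol_\varphi(x)\leq P(x)^2$.

Let $\cY$ be the normalized blow-up of $Y\times\mP^1$ along the flag ideal $\sum\fa_jt^{-kx_j}$. The class $\cL$ is defined on $\cY$. For a divisor $B$ on $Y$, write $\widetilde B$ for the closure of $B\times\C^*$ in $\cY$. Then
\begin{equation*}
 V\int v(B)\MA(\varphi)=(B-\widetilde B)\cdot\cL^2.
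\end{equation*}
The flag ideal is monomial with respect to $E$ and $t$. Hence $\MA(\varphi)$ is supported on monomial valuations, and for these $A_X(v)=v(E+K_{Y/X})$. If $E_i$ is exceptional, $\widetilde E_i$ is contracted in the original test configuration, so $\widetilde E_i\cdot\cL^2=0$. Thus \eqref{eq:NA} becomes
\begin{equation}\label{eq:toroidal}
 VM^{\NA}(\varphi)=K_Y\cdot\cL^2+\sum_i(E_i-\widetilde E_i)\cdot\cL^2+\frac{\bar S}3\cL^3.
\end{equation}

Let $C\subset Y$ be a smooth irreducible curve, and retain only the indices $j$ with $C\not\subset\supp Z_j$. Let $x_C$ be the largest retained $x_j$. For $p\in C$, let $h_p$ be the hull of the retained numbers $\ord_p(Z_j\vert_C)$. The multiplicity of a monomial ideal in two variables is twice the area under its Newton polygon. Applying this on $C\times\mP^1$ gives
\begin{equation*}
 \widetilde C\cdot\cL^2=2x_C\,L\cdot C-2\sum_p\int_{-\infty}^{x_C}h_p(x)\,dx.
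\end{equation*}
If $C$ is a general member of a very ample system, then $\widetilde C$ is the pull-back of $C$, $x_C=0$, and $\sum_ph_p=Z\cdot C$. By linearity,
\begin{equation}\label{eq:mixed}
 B\cdot\cL^2=-2\int_{-\infty}^0Z(x)\cdot B\,dx
\end{equation}
for every divisor $B$ on $Y$.

If $C=E_i$, then $z_i(x)=0$ exactly for $x\leq x_C$. At a point $p\in E_i\cap E_l$ we have $h_p\geq z_l$, since fewer indices enter the hull. Together with \eqref{eq:mixed}, this gives
\begin{equation}\label{eq:restricted}
 (E_i-\widetilde E_i)\cdot\cL^2\geq2\int_{\{z_i>0\}}P(x)\cdot E_i\,dx.
\end{equation}
Finally, $\cL^3/3=-\int_{-\infty}^0(V-\vol_\varphi)\,dx$. Substituting into \eqref{eq:toroidal} and \eqref{eq:NA}, and using $\bar SV=-2K_X\cdot L$, we obtain \eqref{eq:sliceM} and \eqref{eq:sliceJ}.

For the converse, pull $Z$ back to a model on which it has simple normal crossing support together with the exceptional curves. Let $\fa_j$ be the base ideal of $H^0(Y,kP(x_j))\subset H^0(X,kL)$, for $k$ divisible. These ideals define $\varphi_Z$, with $Z_j=Z(x_j)$. The data are already convex, so the construction returns $Z$, and \eqref{eq:restricted} is an equality. Since $Z(x)$ is a convex combination of two consecutive $Z_j$, every section vanishing along $lZ(x)$ satisfies $v(s)/l+\varphi_Z(v)\geq x$. Hence $\vol_\varphi(x)=P(x)^2$ almost everywhere.
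\end{proof}

\begin{prop}\label{prop:approx}
For every profile $Z$ there are test configurations $\varphi_k$, converging uniformly to $\varphi_Z$, such that $\mu_{\varphi_k}\to\mu_Z$ weakly with uniformly bounded supports and
\begin{equation*}
 M^{\NA}(\varphi_k)\to M(Z),\qquad
 V(I-J)^{\NA}(\varphi_k)\to2\int_{-\infty}^{x_+}P\cdot Z\,dx.
\end{equation*}
\end{prop}
\begin{proof}
Replace $Z$ by $(1-\e)Z$, and interpolate it affinely on a fine rational grid ending slightly below $x_+$. At a node, the nef class is now the sum of a nef class and $\e L$, so the curves orthogonal to it are $\pi$-exceptional. They contract to rational singularities on a projective surface \cite{Art62}. The class descends to this surface, where it is ample by the Nakai--Moishezon criterion.

Convexity, the vanishing of given coefficients, and orthogonality to these curves are rational linear conditions on the values at the nodes. Ampleness is open. We may therefore perturb the values to rational ones, keeping the same vanishing coefficients, so that the converse part of Proposition~\ref{prop:slice} applies.

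As the approximation is refined, the supports converge for all but finitely many $x$. Dominated convergence gives the stated limits. In \eqref{eq:potential}, only bounded values of $x$ and $v(Z(x))$ contribute to the maximum. Our operations amount to small shifts in $x$ and to multiplying coefficients by factors close to one, so the potentials converge uniformly.
\end{proof}

\section{A priori estimates for the destabilizing curve}
\subsection{The degree bound}
The next lemma is the source of all the finiteness in this paper. It places no lower bound on the nonzero coefficients of $Z$.

\begin{lem}\label{lem:degree}
Let $Z\geq0$, let $P=L-Z$ be nef, and suppose that
\begin{equation}\label{eq:negative}
 \kappa(Z)<mP^2+\frac{P\cdot Z}{2mV}.
\end{equation}
Then $P^2\geq c_0$, and the reduced curve $D:=\pi_*Z_{\red}$ satisfies $L\cdot D\leq d_0$.
\end{lem}
\begin{proof}
Write $e=e(Z)$. By \eqref{eq:K} and \eqref{eq:alpha}, we have $e<mP^2+e/2$. Consequently $P^2>0$ and
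\begin{equation}\label{eq:fat}
 e<2mP^2,\qquad L\cdot P=P^2+P\cdot Z\leq P^2+mVe<3m^2VP^2.
\end{equation}
Combining this with $VP^2\leq(L\cdot P)^2$ gives $P^2\geq c_0$.

Put $d=L\cdot D$. Factor $\pi$ into point blow-ups, and let $F_i$ be the total transforms of their exceptional curves. Thus $F_i\cdot F_j=-\delta_{ij}$ and $K_{Y/X}=\sum F_i$. The strict transform of $D$ is $R=D-\sum\mu_iF_i$, with integers $\mu_i\geq0$. It is reduced and has at most $d$ components, so adjunction gives
\begin{equation*}
 D^2+K_X\cdot D-\sum\mu_i(\mu_i-1)=(K_Y+R)\cdot R\geq-2d.
\end{equation*}
Consider the class
\begin{equation*}
 R':=R+\sum_{\mu_i\geq1}F_i=D-\sum(\mu_i-1)_+F_i.
\end{equation*}
It satisfies
\begin{equation*}
 L\cdot R'=d,\qquad 0\leq P\cdot R'\leq e,\qquad
 (R')^2\geq-K_X\cdot D-2d\geq-3md.
\end{equation*}
By the Hodge index theorem, $\norm{a}^2:=2(P\cdot a)^2/P^2-a^2$ defines a Euclidean norm on $N^1(Y)_\R$, and $\abs{a\cdot b}\leq\norm{a}\norm{b}$. From \eqref{eq:fat} and $P^2\leq L\cdot P\leq V$, we obtain
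\begin{equation*}
 \norm{L}^2\leq6m^2V^2,\qquad \norm{R'}^2\leq8m^2V+3md.
\end{equation*}
Hence $d^2\leq48m^4V^3+18m^3V^2d$, which implies $d\leq25m^3V^2$.
\end{proof}

\subsection{Descent to the minimal log resolution}

\begin{lem}\label{lem:push}
Let $Z$ be a profile, and put $D=\pi_*Z(x_+)_{\red}$. There is a profile $Z'$ on $Y_D$, supported on the total transform of $D$ and with the same $x_+$, such that for every $x$,
\begin{equation*}
 \kappa(Z')\leq\kappa(Z),\qquad (P')^2\geq P^2,\qquad L\cdot P'=L\cdot P.
\end{equation*}
\end{lem}
\begin{proof}
We may assume that $Y$ dominates $Y_D$ through a morphism $f$. Put $Z'=f_*Z$. On surfaces, push-forward preserves nefness and does not decrease self-intersection. It remains to compare $\kappa$. Write
\begin{equation*}
 K_Y+Z_{\red}=f^*(K_{Y_D}+Z'_{\red})+\sum_Ga_GG,
\end{equation*}
where $G$ runs over the $f$-exceptional curves. If $G\subset Z_{\red}$, then $a_G$ is a log discrepancy of the simple normal crossing pair $(Y_D,Z'_{\red})$, so $a_G\geq0$. Otherwise $0\leq P\cdot G=-Z\cdot G\leq0$. Intersecting with $P$ proves the claim.
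\end{proof}

\subsection{Finiteness of numerical types}
Nefness of an $\R$-divisor is not an open condition in families \cite{Les14}. The lower bound $P^2\geq c_0$ removes this difficulty.

\begin{lem}\label{lem:types}
Let $(X_s,L_s)_{s\in S}$ be a smooth family of non-uniruled polarized surfaces over a scheme of finite type, with common $m$ and $V$. There are finitely many varieties $T\to S$, parametrizing pairs $(X_s,D)$ with $D$ reduced and $L\cdot D\leq d_0$, with the following properties.
\begin{itemize}
\item[$(1)$] Every such pair occurs in some $T$.
\item[$(2)$] Along $T$, the components $E_i$ of the total transform of $D$ in $Y_D$ can be labelled so that $L\cdot E_i$, $K_{Y_D}\cdot E_i$, $E_i\cdot E_j$ and $K_X\cdot L$ are constant.
\item[$(3)$] For $z\geq0$ and $P=L-\sum z_iE_i$ with $P^2\geq c_0$, nefness of $P$ is equivalent to a finite list of rational linear inequalities in $z$, which depends only on $T$.
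\end{itemize}
\end{lem}
\begin{proof}
The pairs are parametrized by a scheme of finite type. By Noetherian induction and finite base changes, we can cover it by finitely many varieties $T$ over which the minimal log resolutions and the components $E_i$ form smooth families. This gives (1) and (2). Fix a relatively ample class $H$ on such a family, and a constant $c$ such that $2+K_{Y_D}\cdot C\leq cH\cdot C$ for every curve $C$ in a fiber.

We include in the list the necessary conditions $z_i\leq mVA_X(E_i)$ and $L\cdot P\geq0$. The classes $P$ under consideration then range over a compact subset of the open positive cone. So there is a uniform $\e>0$ such that $P-\e H$ is big.

Suppose that $P\cdot C<0$ for an irreducible curve $C$, and let $n$ be the coefficient of $C$ in the negative part of the Zariski decomposition of $P-\e H$. Then
\begin{equation*}
 nC^2\leq(P-\e H)\cdot C<-\e H\cdot C.
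\end{equation*}
Adjunction gives $-C^2\leq cH\cdot C$, so $n>\e/c$. Since $nH\cdot C\leq H\cdot P$, the degree $H\cdot C$ is uniformly bounded.

Nefness is therefore tested on the effective divisors of bounded degree. These give finitely many vectors $(L\cdot C,E_1\cdot C,\dots,E_r\cdot C)$, each occurring on a constructible subset of $T$. Subdividing $T$ proves (3).
\end{proof}

We call these varieties $T$ the {\em types}. Surfaces embedded with degree $m^2V$ form a bounded family. Hence the number $r$ of components $E_i$ of a standard profile is bounded in terms of $m$ and $V$.

\section{Regularity of minimizing profiles}
In this section $E_1,\dots,E_r$ are nonzero effective $\R$-divisors with $E_i\cdot E_j\geq0$ for $i\ne j$, and $\Lambda,\chi$ are classes. Let $\sigma$ be a positive, strictly decreasing affine function on an open interval $U$. For $z\in\R^r$, put
\begin{equation*}
 P=\Lambda-\sum z_iE_i,\qquad w_i:=P\cdot E_i,\qquad \chi_i:=\chi\cdot E_i,\qquad
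 g:=2\chi\cdot P-\sigma P^2.
\end{equation*}
Then
\begin{equation*}
 \frac{\partial g}{\partial z_i}=2u_i,\qquad u_i:=\sigma w_i-\chi_i.
\end{equation*}
Let $z\colon U\to\R^r$ have convex nondecreasing coordinates, with $P(x)$ nef and big. A {\em competitor} is a map with convex coordinates which agrees with $z$ outside a compact subinterval and satisfies $w_i\geq0$ for all $i$. We call $z$ {\em minimizing} if no competitor decreases $\int g\,dx$.

\begin{prop}\label{prop:regularity}
If $z$ is minimizing, then $U$ is a union of at most $N(r)$ intervals, on each of which
\begin{equation*}
 z(x)=A+Bx+C/\sigma(x).
\end{equation*}
The vector $C$ belongs to a finite set determined by the numbers $E_i\cdot E_j$ and $\chi_i$.
\end{prop}
\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. If $E_i^2\geq0$, then $w_i>0$ by the Hodge index theorem. If $E_i^2<0$, let $\hat z_i(x)$ be the value of the $i$-th coordinate for which $w_i=\max\{\chi_i,0\}/\sigma$, the other coordinates being fixed. Explicitly,
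\begin{equation*}
 \hat z_i=\frac1{\abs{E_i^2}}\Bigl(\frac{\max\{\chi_i,0\}}{\sigma}-\Lambda\cdot E_i+\sum_{j\ne i}z_jE_j\cdot E_i\Bigr).
\end{equation*}
This function is convex. If $z_i>\hat z_i$, lowering $z_i$ towards $\hat z_i$ strictly decreases $g$ and keeps every $w_j$ nonnegative.

\smallskip
{\em Step 1: lowering a coordinate.} Suppose that $E_i^2<0$ and $z_i\geq\hat z_i$ on an open interval. If equality holds at two of its points, we may replace $z_i$ by $\hat z_i$ between them. The result is convex, so minimality shows that the contact set is an interval.

Suppose next that $z_i>\hat z_i$ on an interval. Between two points of differentiability, replace $z_i$ by the maximum of $\hat z_i$ and the tangent lines at these points. By minimality this changes nothing. Thus $z_i$ is affine on the interval except for at most one break. The same argument, with the tangent lines alone, applies when $E_i^2\geq0$ and $u_i>0$, because lowering $z_i$ then does not decrease $u_i$.

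\smallskip
{\em Step 2: the indices with $\chi_i<0$.} For such an index, either $w_i>0$ throughout, or $E_i^2<0$ and $z_i\geq\hat z_i$ throughout. By Step 1, the zero set of $w_i$ is an interval. On its interior we eliminate $z_i=\hat z_i$, replacing $\Lambda$ and the other $E_j$ by their projections to $E_i^\perp$. The divisors
\begin{equation*}
 E_j+\frac{E_j\cdot E_i}{\abs{E_i^2}}E_i\qquad(j\ne i)
\end{equation*}
are effective and meet nonnegatively. A competitor for the new problem gives one for the old problem, since the formula for $\hat z_i$ preserves convexity. The induction hypothesis therefore applies on this interval.

After cutting $U$ at no more than $2r$ points, we may thus assume that
\begin{equation}\label{eq:positive}
 w_j>0\text{ on }U\quad\text{whenever }\chi_j<0.
\end{equation}

\smallskip
{\em Step 3: raising a coordinate.} We claim that $z_i$ is affine on every compact interval $[a,b]$ on which $u_i<0$. Let $h\geq0$ be the affine interpolation of $z$ on $[a,b]$ minus $z$, extended by zero. Suppose that $h_i\ne0$, and let $y$ be obtained from $z$ by adding $\e h_i$ to the $i$-th coordinate. The coordinates of $y$ are convex. For small $\e>0$ we have $g(y)\leq g(z)$, strictly where $h_i>0$.

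The vector $z+\e h$ dominates $y$ and satisfies all the inequalities $w_j\geq0$. Lemma~\ref{lem:least} therefore defines $\tilde z(x):=\Pi(y(x))$, with $z\leq\tilde z\leq z+\e h$. A convex combination of $\tilde z(x)$ and $\tilde z(x')$ lies in $\cN$ and dominates $y$ at the corresponding intermediate point. Hence $\tilde z$ has convex coordinates, and it is a competitor.

Put $\Gamma=\sum(\tilde z_j-y_j)E_j$, and let $\tilde P$ be the class associated with $\tilde z$. Every $E_j$ occurring in $\Gamma$ is orthogonal to $\tilde P$. For small $\e$, \eqref{eq:positive} shows that these indices have $\chi_j\geq0$. Moreover $\tilde P^2>0$, so $\Gamma^2\leq0$. Thus
\begin{equation*}
 g(\tilde z)-g(y)=-2\chi\cdot\Gamma+\sigma\Gamma^2\leq0.
\end{equation*}
This contradicts minimality and proves the claim.

\smallskip
{\em Step 4: counting the pieces.} If $E_i^2\geq0$, then $w_i$ is positive and nonincreasing, so $u_i$ is strictly decreasing. By Steps 1 and 3, $z_i$ has at most three affine pieces. If $E_i^2<0$ and $\chi_i<0$, then \eqref{eq:positive} and Step 1 give at most two.

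Suppose that $E_i^2<0$ and $\chi_i\geq0$, so that $u_i$ has the sign of $z_i-\hat z_i$. On a component of $\{u_i<0\}$, the function $z_i$ is affine, and so $z_i-\hat z_i$ is concave and negative. It cannot vanish at both ends. Every such component therefore reaches an end of $U$, and $\{u_i\geq0\}$ is an interval. By Step 1, the interior of this interval consists of one contact interval and at most two others, each containing at most one break.

It follows that $U$ splits into at most $6r+1$ intervals such that, on each of them and for every $i$, either $z_i$ is affine or $u_i\equiv0$. Fix one with nonempty interior, and let $\Sigma$ be the set of indices with $u_i\equiv0$.

The matrix $(E_i\cdot E_j)_{i,j\in\Sigma}$ is negative definite. Otherwise the Perron--Frobenius theorem gives a nonzero combination $G=\sum_{i\in\Sigma}b_iE_i$, with $b_i\geq0$, such that $G\cdot E_j\geq0$ for every $j$. Then $P\cdot G$ is positive and nonincreasing, so $\sigma P\cdot G$ is strictly decreasing. But $\sigma P\cdot G=\chi\cdot G$ is constant, which is a contradiction.

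We can therefore solve the linear equations $w_i=\chi_i/\sigma$ for the coordinates $z_i$ with $i\in\Sigma$. This gives the asserted form, with $C$ determined by $\Sigma$ and by the eliminations made in Step 2.
\end{proof}

The proposition applies to a profile as follows. Cut its domain at the points $\inf\{x:z_i(x)>0\}$. On each of the resulting open intervals, $Z_{\red}$ is constant, so $\kappa(Z)=(K_Y+Z_{\red})\cdot P$ is linear in $P$. We use only the components of $Z_{\red}$. A competitor supported on $[a,b]$ lies between $z(a)$ and $z(b)$. It therefore has the same support, and its class is nonnegative on all other curves because $P(b)$ is nef. Thus every competitor is again a profile.

We fix $N$ as a bound for the total number of pieces obtained in this way from a standard profile. It depends only on $m$ and $V$.

\section{Completion of the proofs and the case of minimal surfaces}
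\subsection{The optimal destabilizer}
Put $g_x(Z):=2\kappa(Z)+xP^2$, so that $g_x(0)=(x-\bar S)V$. Integration by parts gives
\begin{equation}\label{eq:F}
 VF(Z)=\int_{-\infty}^{x_+}\bigl[g_x(Z(x))-g_x(0)\bigr]dx+\frac V2(x_+-\bar S)^2.
\end{equation}
By \eqref{eq:K} and \eqref{eq:PZ},
\begin{equation}\label{eq:coercive}
 g_x(Z)-g_x(0)\geq(\abs{x}-2m)(V-P^2)\qquad(x\leq0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:HN}]
Let $\varphi$ be a test configuration, and let $Z$ be the profile given by Proposition~\ref{prop:slice}. The same integration by parts shows that
\begin{equation*}
 VF(\varphi)\geq\int_\R\Bigl[\bigl(2\kappa(Z(x))+x\vol_\varphi(x)\bigr)\mathbf 1_{\{x\leq x_+\}}-g_x(0)\mathbf 1_{\{x\leq\bar S\}}\Bigr]dx.
\end{equation*}
Let $x^*$ be the supremum of the points $x\leq\min\{x_+,0\}$ with $g_x(Z(x))<0$. For almost every $x\in(x^*,x_+]$, the term $2\kappa+x\vol_\varphi$ is nonnegative. Indeed, it is at least $g_x(Z(x))$ when $x\leq0$, and $\kappa\geq0$ always holds. For $x\leq x^*$, it is again at least $g_x(Z(x))$. Restricting $Z$ to $(-\infty,x^*]$, we obtain a profile with $F(Z)\leq F(\varphi)$.

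If $x^*\leq-2m$, then $F(Z)\geq0$ by \eqref{eq:coercive}, and we replace $Z$ by the zero profile with $x_+=\bar S$. Otherwise \eqref{eq:negative} holds at points tending to $x^*$. By continuity of the coefficients, Lemma~\ref{lem:degree} bounds $P(x^*)^2$ and the support of $Z(x^*)$. Lemma~\ref{lem:push} then replaces $Z$ by a standard profile without increasing $F$. Together with Propositions~\ref{prop:donaldson} and \ref{prop:approx}, this proves
\begin{equation}\label{eq:reduction}
 -\frac12\inf\Cal^2=\inf_ZF(Z)=\inf\{F(Z):Z\text{ standard},\ -2m\leq x_+\leq0\}.
\end{equation}

By Lemma~\ref{lem:types}, it suffices to minimize on each of finitely many surfaces $Y_D$. We temporarily enlarge the class of profiles by asking only that the $z_i$ be convex and nondecreasing, and we define $F$ by \eqref{eq:F}.

The coefficients are uniformly bounded by \eqref{eq:alpha}. A minimizing sequence therefore has a subsequence along which $x_+$ converges and the coefficients converge locally uniformly below the limiting endpoint. Define the limit at that endpoint by continuity. Since $P(x)^2$ is nonincreasing, the bound $P(x_+)^2\geq c_0$ persists. The function $\kappa$ is lower semicontinuous, because $P\cdot E_i\geq0$. The integrand of \eqref{eq:F} is uniformly bounded on $[-2m,0]$ and nonnegative to its left. Fatou's lemma shows that the limit is a minimizer.

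Proposition~\ref{prop:regularity}, with $\sigma(x)=-x$, gives at most $N$ pieces of the form $A+Bx+C/x$. On the unbounded piece, $B=0$ since $Z$ is bounded. If $A$ or $C$ were nonzero, then
\begin{equation*}
 V-P^2=2L\cdot Z-Z^2\geq c/x^2\qquad(x\ll0)
\end{equation*}
for some $c>0$. By \eqref{eq:coercive}, $F(Z)$ would be infinite. Hence $Z(x)=0$ for $x\ll0$, and the minimizer is a standard profile. This proves \eqref{eq:main}.

For any minimizer $Z$, \eqref{eq:wasserstein} and Proposition~\ref{prop:approx} give
\begin{equation*}
 W_2(\nu_\omega,\mu_Z)^2\leq\Cal(\omega)^2-\inf\Cal^2.
\end{equation*}
Thus $\nu_{\omega_j}\to\mu_Z$ for every minimizing sequence, and $\mu_Z$ is independent of $Z$.

Finally, suppose that $c:=\inf\Cal>0$. Let $\ell$ be the maximal ray of $\varphi_Z-\bar S$, and let $\ell_k$ be the rays of the approximants $\varphi_k-\bar S$, all with the same initial point. Uniform convergence of the potentials gives $\abs{\ell_{k,t}-\ell_t}\leq\e_kt$ with $\e_k\to0$. The radial K-energy is lower semicontinuous \cite{DL20}, so
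\begin{equation*}
 M^{\rad}(\ell)+\tfrac12\norm{\ell}_2^2\leq F(Z)=-\tfrac12c^2.
\end{equation*}
Xia proved that $-M^{\rad}\leq c\norm{\cdot}_2$ on all finite-energy $L^2$ rays, and that the ratio is maximized by a unique ray up to scaling \cite[Theorem 1.1 and Corollary 1.2]{Xia21}. The two inequalities force $\norm{\ell}_2=c$ and $M^{\rad}(\ell)=-c^2$. Hence $\ell$ is that ray.
\end{proof}

\subsection{Families}
\begin{proof}[Proof of Theorem \ref{thm:families}]
We may assume that $S$ is connected and choose one $m$ for all fibers. By Lemma~\ref{lem:types}, the coefficient functions of standard profiles form the same set for all members of a type $T$. The quantities $F(Z)$ and $\mu_Z$ depend only on these functions and on $T$. Let $F_T$ be the minimum of $F$ on this set, with $-2m\leq x_+\leq0$, and let $\mu_T$ be the measure of a minimizer. By \eqref{eq:reduction},
\begin{equation*}
 \inf_{\omega\in c_1(L_s)}\Cal(\omega)^2=-2\min\{F_T:s\text{ lies in the image of }T\}.
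\end{equation*}
Moreover $\mu_{(X_s,L_s)}=\mu_T$ for any $T$ attaining this minimum. There are finitely many types, and their images are constructible. This proves the first assertion.

A positively curved Hermitian metric on $L_s$ extends to the nearby fibers, and its scalar curvature varies continuously. Hence $\inf\Cal$ is upper semicontinuous in the classical topology. Its superlevel sets are constructible and classically closed, so they are Zariski closed. Since $\inf\Cal$ takes finitely many values, its zero set is Zariski open. By Proposition~\ref{prop:donaldson}, this set is the K-semistable locus.
\end{proof}

\subsection{The numerical criterion}
\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Necessity follows from Propositions~\ref{prop:YTD} and \ref{prop:approx}, because $P\cdot Z>0$ wherever $Z\ne0$ and $P^2>0$. If $\bar S=0$, then $K_X\equiv0$, and Yau's theorem gives a cscK metric and hence K-semistability. We may therefore assume that $s:=-\bar S>0$. For $0\leq\delta\leq\min\{s/4,(2mV)^{-1}\}$, put
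\begin{align*}
 G_\delta(Z)&:=2\kappa(Z)-2\delta L\cdot P-(s-2\delta)P^2\\
 &\phantom{:}=2\kappa(Z)-2\delta P\cdot Z-sP^2.
\end{align*}

We first prove the following claim. If some test configuration satisfies $M^{\NA}<\delta(I-J)^{\NA}$, then there is a standard profile, piecewise affine with at most $N$ pieces, such that $\int G_\delta\,dx<0$.

Proposition~\ref{prop:slice} gives a profile with $\int G_\delta\,dx<0$. Cut it off at the supremum of the points where $G_\delta<0$. At such points \eqref{eq:negative} holds. By Lemmas~\ref{lem:degree} and \ref{lem:push}, we may take the profile to be standard. After an affine change of $x$, we have $x_+=0$ and $Z(-1)=0$.

For $\e>0$, minimize
\begin{equation*}
 \int_{-1}^0\bigl[G_\delta(Z(x))+\e xP(x)^2\bigr]dx
\end{equation*}
among the standard profiles on this $Y_D$ with $x_+=0$ and $Z(-1)=0$. A minimizer exists by the compactness argument used above. Apply Proposition~\ref{prop:regularity} with
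\begin{equation*}
 \chi=K_Y+Z_{\red}-\delta L,\qquad \sigma(x)=s-2\delta-\e x.
\end{equation*}
The vectors $C$ lie in a finite set independent of $\e$. A subsequential limit as $\e\to0$ is therefore piecewise affine with at most $N$ pieces. By lower semicontinuity, it satisfies $\int G_\delta\,dx<0$. This proves the claim. The case $\delta=0$ is the criterion for K-semistability.

Suppose now that there is no cscK metric. By Proposition~\ref{prop:YTD}, the claim gives profiles $Z_\delta$, with $x_+=0$, for a sequence $\delta\to0$. Passing to a subsequence and using Lemma~\ref{lem:types}, we may regard them as profiles on a single $Y_D$.

If $\max_iz_i\leq c_1$, then $e(Z)\geq P\cdot Z/c_1$. For a standard profile we also have $L\cdot P\geq c_0$, so \eqref{eq:K} and \eqref{eq:PZ} give
\begin{equation*}
 G_\delta(Z)\geq2e(Z)-2mL\cdot Z-2\delta P\cdot Z
 \geq2\Bigl(\frac1{c_1}-\frac{mV}{c_0}-\delta\Bigr)P\cdot Z.
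\end{equation*}
Fix $c_1>0$ so small that the right-hand side is at least $P\cdot Z$. Some coefficient of $Z_\delta$ must then exceed $c_1$. We rescale $x$ so that the largest coefficient of $Z_\delta(-1)$ equals $c_1$.

The integrands are now uniformly bounded on $[-1,0]$, and they are at least $P\cdot Z_\delta\geq0$ for $x\leq-1$. A subsequential limit $Z$ is nonzero and piecewise affine with at most $N$ pieces. Fatou's lemma gives $M(Z)\leq0$. On its unbounded piece $Z$ is constant. This constant is zero, since otherwise the integral would be $+\infty$. Thus $Z$ is a nonzero standard profile of the required form with $M(Z)\leq0$.
\end{proof}

\subsection{Minimal surfaces}
For a contractible curve $\Gamma$, let $B_\Gamma$ be the divisor supported on $\Gamma$ such that $K_X+B_\Gamma$ is orthogonal to every component of $\Gamma$. The contraction has log canonical singularities exactly when the pair $(X,B_\Gamma)$ is log canonical.

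\begin{proof}[Proof of Theorem \ref{thm:dream}]
Suppose first that all contractions are log canonical, and let $L$ be ample. As before, we may assume that $s=-\bar S>0$. By Theorem~\ref{thm:criterion}, it suffices to show that $2\kappa(Z)>sP^2$ whenever $Z\ne0$ and $P=L-Z$ is nef and big. Put $Z_X=\pi_*Z$, $P_X=\pi_*P$ and $D=\pi_*Z_{\red}$.

The class $sL-K_X$ has square $K_X^2\geq0$ and positive degree, so it is pseudoeffective. Let $B\geq0$ be the least divisor supported on $D$ such that $sL-K_X-B$ is nonnegative on every component of $D$. It exists by Lemma~\ref{lem:least}, and it is dominated by the negative part of $sL-K_X$. Its support $\Gamma$ is therefore contractible. For a component $C$ of $\Gamma$, we have
\begin{equation*}
 (B-B_\Gamma)\cdot C=(K_X+B)\cdot C=sL\cdot C>0.
\end{equation*}
It follows that $K_X+B$ is nef, and that every coefficient of $B$ on $\Gamma$ is smaller than the corresponding coefficient of $B_\Gamma$. Hence $(X,B)$ is klt.

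Exceptional curves outside $Z_{\red}$ are orthogonal to $P$, and $\Gamma\subset D$. Thus
\begin{equation*}
 \kappa(Z)=(K_X+B)\cdot P_X+\sum_{G\subset Z_{\red}}A_{(X,B)}(G)\,P\cdot G>(K_X+B)\cdot P_X.
\end{equation*}
The inequality is strict because $P\cdot Z>0$. Since $P^2\leq P_X^2$, it remains to prove that $q(1)\geq0$, where
\begin{equation*}
 q(t):=2(K_X+B)\cdot(L-tZ_X)-s(L-tZ_X)^2.
\end{equation*}
We have $q(0)=2B\cdot L\geq0$ and $q'(0)=2(sL-K_X-B)\cdot Z_X\geq0$. If $Z_X^2\leq0$, then $q$ is convex, and we are done. Otherwise $q$ is concave, and $L-tZ_X$ reaches the boundary of the positive cone at some $t_0\geq1$. There $q(t_0)\geq0$, because $K_X+B$ is nef. Hence $q(1)\geq0$ in this case too.

Conversely, let $\Gamma$ be a connected contractible curve whose contraction is not log canonical. Take an ample class $H$. There is a $\Q$-divisor $\Theta$, with positive coefficients on all of $\Gamma$, such that $L_0:=H+\Theta$ is orthogonal to $\Gamma$. The class $L_0$ is nef and big.

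Let $E=\sum E_i$ be the reduced total transform of $\Gamma$ on $Y_\Gamma$. Let $a=\sum a_iE_i$ have the same intersection numbers with the $E_i$ as $K_{Y_\Gamma}+E$. The $a_i$ are the log discrepancies of the singularity, so one of them is negative. By Lemma~\ref{lem:least}, there is a least divisor $Z_1\geq-a$ supported on $E$ with $Z_1\cdot E_i\leq0$ for all $i$. It is nonzero, and since $E$ is connected and negative definite, all its coefficients are positive. The same lemma gives $(Z_1+a)\cdot Z_1=0$, that is, $(K_{Y_\Gamma}+E)\cdot Z_1=-Z_1^2$.

For small $y>0$, the class $L_0-yZ_1$ is nef, since it is nonnegative on $E$ and $yZ_1\leq\Theta$. With $s_0=2K_X\cdot L_0/L_0^2$, we find
\begin{equation*}
 2(K_{Y_\Gamma}+E)\cdot(L_0-yZ_1)-s_0(L_0-yZ_1)^2=y(2-s_0y)Z_1^2<0.
\end{equation*}
Fix a small $c>0$, and consider $Z(x)=(x+c)_+Z_1$ with $x_+=0$. It is a profile for the ample $\Q$-line bundle $L_0+\e H$, and $M(Z)<0$ for small rational $\e>0$ by continuity. By Proposition~\ref{prop:approx}, this polarization is K-unstable, so its class contains no cscK metric.
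\end{proof}

\end{document}
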